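\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bc}{\mathbf c}
\newcommand{\dimer}{\mathsf d}
\newcommand{\wall}{\mathfrak w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
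\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\trunc}{trunc}

\begin{document}

\title{Polynomial-time computation of critical XXZ ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ground state of the spin-$\frac12$ XXZ chain on $\Z/n\Z$ for
$-\frac12\le\Delta\le1$, a gapless range that includes the Heisenberg
antiferromagnet. Ground states of such critical chains are expected to be
computable in polynomial time, in the form of matrix product states. For gapped
chains this is a theorem of Landau, Vazirani and Vidick, while for interacting
critical chains the case made by Verstraete and Cirac rests on unproved
hypotheses. Here we give, for every $\delta>0$, a deterministic algorithm that
outputs a matrix product state within distance $\epsilon$ of the ground state in
time $n^{O(1)}\epsilon^{-\delta}$. The main step is to show that only
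$O(\log n)$ clusters of an associated planar percolation cross a pinched layer,
so that the layer can be cut at polynomial cost.
\end{abstract}

\maketitle

\section{Introduction}

The XXZ chain is the basic example of an interacting quantum spin system in one
dimension. For even $n\ge4$ and anisotropy $\Delta$, its Hamiltonian acts on
$(\mathbb C^2)^{\otimes n}$ by
\[
H_n=\sum_{x\in\Z/n\Z}\big(-\mathsf X_x\mathsf X_{x+1}-\mathsf Y_x\mathsf Y_{x+1}
+\Delta\,\mathsf Z_x\mathsf Z_{x+1}\big)\,,
\]
where $\mathsf X,\mathsf Y,\mathsf Z$ are the Pauli matrices. Rotating every
other spin reverses the signs of the first two terms, so $\Delta=1$ is the
Heisenberg antiferromagnet. At $\Delta=0$ the chain reduces to free fermions.
For $-1<\Delta\le1$ the ground state is unique, and the chain is critical, with
an energy gap of $O(1/n)$ (see~\cite{AL86} and~\cite[\S2.5]{Ta20}). We write
$\psi_n$ for the normalized ground state, which is a nonnegative function of the
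eigenvalues $s\in\{\pm1\}^n$ of the operators $\mathsf Z_x$.

The standard way to compute such a vector is the density matrix renormalization
group (DMRG) of White~\cite{Wh92}. It searches among the \emph{matrix product
states} (MPS) of a given \emph{bond dimension} $D$, that is, the vectors
\[
\phi(s)=A_1(s_1)A_2(s_2)\cdots A_n(s_n)
\]
in which each $A_x(\pm1)$ is a matrix with at most $D$ rows and columns. Every
vector has this form with $D=2^{n/2}$, and the Bethe ansatz gives an explicit
such representation of $\psi_n$ (see~\cite{KM10}). The question is whether a
good approximation with polynomial $D$ exists, and whether it can be found in
polynomial time.

For chains with a uniformly positive gap, existence was proved by
Hastings~\cite{Ha07}, and a polynomial-time algorithm was given by Landau,
Vazirani and Vidick~\cite{LVV15}; see also~\cite{ALVV17}. These bounds are at
least exponential in the inverse gap, and say nothing when the gap is $O(1/n)$.

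For critical chains, Verstraete and Cirac~\cite{VC06} observed that polynomial
time would follow from three hypotheses: that a R\'enyi entanglement entropy of
some order $\alpha<1$ is $O(\log n)$, as conformal field theory
predicts~\cite{CC04}; that the gap is at least an inverse polynomial; and that
some DMRG-like procedure reaches the global optimum efficiently. (A bound on the
von Neumann entropy would not be enough, even for existence~\cite{SWVC08}.) At
$\Delta=0$ the entropies are accessible through determinants~\cite{JK04}, and
polynomial bond dimension is known to suffice; see~\cite{CT26} for a recent
proof. For $\Delta\ne0$ in the critical range, we know of no polynomial or
quasi-polynomial algorithm for this problem in the literature.

Our main result gives a polynomial-time algorithm for all
$-\frac12\le\Delta\le1$. Time is measured in arithmetic operations on real
numbers, with the singular value decomposition of a $D\times D$ matrix charged
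$D^{O(1)}$.

\begin{maintheorem}\label{mainthm}
Let $\Delta\in[-\frac12,1]$ and $\delta>0$. There exist $C=C(\Delta,\delta)$ and
a deterministic algorithm which, given an even $n\ge4$ and $\epsilon\in(0,1)$,
outputs in time $n^C\epsilon^{-\delta}$ an MPS $\phi$ with
$\|\phi-\psi_n\|\le\epsilon$.
\end{maintheorem}

\begin{remark}
The expectation of a tensor product of single-site operators in an MPS is a
product of $n$ matrices of size $D^2$. Hence every correlation function
$\langle\psi_n,\bigotimes_xO_x\,\psi_n\rangle$ with $\|O_x\|\le1$ can be
computed deterministically, up to an error $\epsilon$, in time
$n^C\epsilon^{-\delta}$. There is no restriction on the number of sites involved
or on their distances.
\end{remark}

\begin{remark}
The condition $\Delta\ge-\frac12$ is what makes the six-vertex model below
positively associated, and our proof does not cover $-1<\Delta<-\frac12$. The
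exponent $C$ depends on crossing probabilities and is not explicit.
\end{remark}

\subsection{Main techniques}

Theorem~\ref{mainthm} is derived from three estimates. The \emph{Schmidt
coefficients} of a vector at the cut $k$ are its singular values when it is
viewed as a matrix with rows $(s_1,\ldots,s_k)$ and columns
$(s_{k+1},\ldots,s_n)$. Let $\dimer=|{+-}\rangle+|{-+}\rangle$, and let $T_n$ be
the six-vertex transfer matrix~\eqref{eq:T}, whose leading eigenvector is
$\psi_n$.

\begin{theorem}\label{thm:three}
Let $\Delta\in[-\frac12,1]$. The following hold for every even $n\ge4$.
\begin{enumerate}[(a)]
\item For every $p\in(0,1]$ there is $C=C(\Delta,p)$ such that the Schmidt
coefficients $(\varsigma_j)$ of $\psi_n$ at any cut $k$ satisfy
$\sum_j\varsigma_j^{\,p}\le(2k)^C$.
\item There is $C_1=C_1(\Delta)$ such that
$\langle\psi_n,\psi_{n-2}\otimes\dimer/\sqrt2\rangle\ge n^{-C_1}$ if $n\ge6$.
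\item There is $c_1=c_1(\Delta)\in(0,1)$ such that, if $\lambda$ is the leading
eigenvalue of $T_n$, all other eigenvalues have modulus at most
$(1-c_1/n)\lambda$.
\end{enumerate}
\end{theorem}

Part~(a) is the first hypothesis of~\cite{VC06}, for every order $\alpha>0$.
Part~(b) is a bound on the orthogonality catastrophe; power laws for overlaps of
this kind are predicted by conformal field theory (see, e.g.,~\cite{DS11}).

\subsubsection{Cutting the bridges of a layer}
Parts~(a) and~(b) use the central idea of Gheissari and Lubetzky~\cite{GL20}, who
studied Glauber dynamics for critical random cluster models. In that model a
crossing pinned at two boundary points, which has probability $n^{-O(1)}$, fails
to decouple its two sides because of long-range connections that they call
bridges. They showed that there are only $O(\log n)$ of these, so that removing
them also costs only a polynomial factor.

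We apply this to the wave function. After a local change of basis, $\psi_n$ is
the partition function of a spin system on a half-cylinder, and this system has
a monotone percolation representation. We separate an interval of length $\ell$
from the rest of the chain by a tent-shaped \emph{layer}, pinched near the two
endpoints. A pinned crossing along the layer decouples the percolation on its
two sides at a cost of $\ell^{O(1)}$. The spins remain coupled through the
clusters that cross parts of the layer, which we again call bridges, and each of
these costs a further factor of $4$. An exponential tail with an unspecified
rate, as in~\cite{GL20}, cannot pay for this, so we show that \emph{every}
exponential moment of the number of bridges is polynomial in $\ell$
(Proposition~\ref{prop:bridges}).

It follows that the transfer matrix of a layer is bounded entrywise by a matrix
of rank one, and that substituting the latter increases any partition function
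by at most $\ell^{O(1)}$ (Proposition~\ref{prop:rank-one}). One layer
gives~(b), and $m$ nested layers give~(a) with $p=2/m$. Ratio mixing for a
percolation representation was first used to bound entanglement by Grimmett,
Osborne and Scudo~\cite{GOS08}, in the off-critical quantum Ising model; see
also~\cite{AW24}.

\subsubsection{Growing the chain}
As in the infinite-system DMRG of~\cite{Wh92}, the algorithm adds two sites at a
time. By~(b), the previous output is a starting vector whose overlap with the
new ground state is an inverse polynomial. We then repeatedly multiply by $T_n$
and truncate the bond dimension. We have no control of the entanglement of the
intermediate vectors, and need none: truncating to a rank much larger than that
of the target barely moves a vector away from the target
(Lemma~\ref{lem:trunc}). This principle is familiar from the trimming step
of~\cite{LVV15} and from iterative hard thresholding~\cite{JTK14}.

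\section{Preliminaries}

In this section we pass from the chain to the six-vertex model
(\S\ref{sub:6v}), and from there to a percolation model (\S\ref{sub:perc}). We
then recall some facts on singular values (\S\ref{sub:sv}). Throughout, we fix
$\Delta\in[-\frac12,1]$ and set $\bc=\sqrt{2+2\Delta}\in[1,2]$. Constants may
depend on $\Delta$, and $C$ may change from line to line.

\subsection{The six-vertex model}\label{sub:6v}
The points of $\Z^2$, or of the cylinder $(\Z/n\Z)\times\Z$, are called
\emph{sites}. A site $(x,y)$ is \emph{black} if $x+y$ is even and \emph{white}
otherwise. A \emph{plaquette} is a unit square whose corners are sites. For a
black site $z$ let $\Lambda_r(z)=z+[-r,r]^2$. We identify a region with the set
of its plaquettes.

A \emph{height function} $h$ assigns integers to sites, even ones to black
sites, so that nearest neighbors differ by one. In each plaquette $h$ is
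constant on at least one of the two diagonals, and the plaquette is \emph{flat}
if it is constant on both. The six-vertex model gives $h$ the weight
$\bc^{\#\{\text{flat plaquettes}\}}$.

\subsubsection*{The transfer matrix}
Describe a row of the cylinder by its increments $s_x=h(x,y)-h(x-1,y)$, which
form an element of $\Omega_n=\{s\in\{\pm1\}^n:\sum_xs_x=0\}$. Summing over the
vertical increments between two consecutive rows gives
\begin{equation}\label{eq:T}
T_n(s,s')=\one\{s\in\Omega_n\}\sum_{t\in\{\pm1\}^{\Z/n\Z}}\ \prod_x
\one\{t_x-t_{x-1}=s'_x-s_x\}\,\bc^{\one\{s_x\ne s'_x\}}\,.
\end{equation}
This matrix is symmetric and commutes with $H_n$; see~\cite[\S5]{DGHMT18}, where
the anisotropy has the opposite sign. It is primitive on $\Omega_n$, since its
diagonal entries and those for exchanging two neighboring spins are positive.
Its Perron vector is therefore an eigenvector of $H_n$. The ground state is
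nonnegative and supported on $\Omega_n$ (see~\cite[\S2.5]{Ta20}), so the two
coincide. Hence, as $M\to\infty$ along even integers,
\begin{equation}\label{eq:limit}
\psi_{n,M}/\|\psi_{n,M}\|\to\psi_n\,,\qquad\text{where}\quad
\psi_{n,M}=T_n^M\,\dimer^{\otimes n/2}\,.
\end{equation}
Note that $\psi_{n,M}(s)$ is the total weight of the height functions on the
rows $0,\ldots,M$ that vanish at the origin, have increments $s$ on row $0$, and
are constant on the black sites of row $M$.

\subsubsection*{Russo--Seymour--Welsh estimates}
Criticality enters only through the following special case of a theorem of
Duminil-Copin, Karrila, Manolescu and Oulamara.

\begin{theorem}[{\cite[Theorem 1.4]{DKMO}}]\label{thm:DKMO}
Let $\bc\in[1,2]$. There exist $r_0,p_0>0$ such that the following holds for all
$r\ge r_0$. In the six-vertex model on $\Lambda_{2r}(z)$, with any admissible
boundary heights of absolute value at most $3$, with probability at least $p_0$
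the box $\Lambda_{r-1}(z)$ is surrounded by a nearest-neighbor circuit on which
$h\ge6$.
\end{theorem}

\subsection{The percolation representation}\label{sub:perc}
The representation below appears in~\cite{GP23,Lis22}, and its monotonicity is
due to Glazman and Lammers~\cite{GlLa}. We include proofs because we need it on
general graphs and with general boundary conditions.

For a finite multigraph $G=(V,E)$ and $\sigma\in\{\pm1\}^V$, let $E(\sigma)$ be
the set of edges whose endpoints have equal spins, and define the
Ashkin--Teller partition function
\begin{equation}\label{eq:Z}
Z(G)=\sum_{\sigma,\tau\in\{\pm1\}^V}\ \prod_{uv\in E(\sigma)}(\bc+\tau_u\tau_v)\,.
\end{equation}
A \emph{configuration} is a pair $\omega=(\sigma,\xi)$, where
$\xi\subset E(\sigma)$ is the set of \emph{open} edges. Let $k(\xi)$ be the
number of clusters of $(V,\xi)$. Since
$\bc+\tau_u\tau_v=(\bc-1)+2\cdot\one\{\tau_u=\tau_v\}$,
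\[
\mu_G(\omega)=\frac{w(\omega)2^{k(\xi)}}{Z(G)}\,,\qquad
w(\omega)=2^{|\xi|}(\bc-1)^{|E(\sigma)\setminus\xi|}\,,
\]
is a probability measure (with $0^0=1$). One recovers $\tau$ by assigning
independent uniform signs to the clusters. We write $\xi^+$ and $\xi^-$ for the
open edges whose endpoints have $\sigma=+1$ and $\sigma=-1$, respectively.

\subsubsection*{Boundary conditions}
A boundary condition $\zeta$ for a set of edges $F$ consists of a set of
boundary vertices, values of $\sigma$ on them, and a partition of them into
\emph{wired} blocks of constant spin. The measure $\mu_F^\zeta$ is defined as
above, with those spins fixed and each block contracted when counting clusters.
The domain Markov property holds: given the edges outside $F$ and the spins at
their endpoints, the restriction $\omega_F$ has law $\mu_F^\zeta$, where $\zeta$
is the boundary condition induced on the vertices that $F$ shares with the other
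edges.

\subsubsection*{Monotonicity}
Write $\omega\le\omega'$ if $\sigma\le\sigma'$, $\xi^+\subset\xi'^+$ and
$\xi^-\supset\xi'^-$. Write $\zeta\le\zeta'$ if the spins are ordered, plus
vertices wired in $\zeta$ are wired in $\zeta'$, and minus vertices wired in
$\zeta'$ are wired in $\zeta$. Ordered configurations induce ordered boundary
conditions. The symmetry $\sigma\mapsto-\sigma$ reverses both orders.

\begin{lemma}\label{lem:mono}
Every $\mu_F^\zeta$ satisfies the FKG inequality, and
$\mu_F^\zeta\preceq\mu_F^{\zeta'}$ if $\zeta\le\zeta'$. An edge whose endpoints
are non-boundary vertices of degree at most $4$ lies in $\xi^+$ with probability
at least $\frac12\cdot82^{-2}$.
\end{lemma}

\begin{proof}
For a set $P$ of vertices, let $z(P)$ be the average of
$\prod(\bc+\tau_u\tau_v)$, the product being over the edges inside $P$, and the
average over the $\tau$ that are constant on blocks. The probability that $P$ is
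the set of plus vertices is proportional to $z(P)z(P^c)$. Let $v\notin P$ be a
non-boundary vertex, and add its edges to $P$ one at a time. This writes
$z(P\cup\{v\})/z(P)$ as a product of factors $\bc+\langle\tau_u\tau_v\rangle$,
with expectations in ferromagnetic Ising models. By Griffiths' inequalities each
factor lies in $[1,3]$ and increases with $P$ and with the wiring inside $P$. So
the conditional odds of $\sigma_v=+1$ are at least $3^{-\deg v}$, and increase
with the other spins and with $\zeta$. By Holley's criterion
\cite[Chapter 2]{Gr06}, the law of $\sigma$ satisfies the first two assertions.

Given $\sigma$, the sets $\xi^+$ and $\xi^-$ are independent random cluster
configurations on the plus and minus subgraphs, with cluster weight $2$ and edge
parameter $2/(\bc+1)$. Each is positively associated and increases
stochastically with its subgraph and wiring, and each available edge is open
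with probability at least $1/\bc\ge\frac12$. The lemma follows by conditioning
on $\sigma$.
\end{proof}

By the first Griffiths inequality, adding an edge multiplies $Z(G)$ by a factor
in $[1,3]$, while an isolated vertex contributes a factor of $4$. This gives the
following.

\begin{fact}\label{fact:surgery}
Identifying two vertices of degree at most $d$ changes $Z(G)$ by a factor
between $1/C(d)$ and $C(d)$.
\end{fact}

\subsubsection*{Relation to height functions}
From now on we identify each plaquette with the edge joining its two black
corners. Let $G_n^+$ be the graph formed by the plaquettes between rows $0$ and
$M$ of the cylinder, with the black sites of row $M$ merged into one vertex. Let
$B$ be the set of black sites of row $0$, and let $G_n$ consist of $G_n^+$ and
its mirror image, glued along $B$. The dependence on $M$ is suppressed, and all
estimates will be uniform in even $M\ge n$.

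Encode $h$ by $\sigma_u=(-1)^{h(u)/2}$ on black sites and
$\eta_v=(-1)^{(h(v)-1)/2}$ on white sites, so that $h(v)-h(u)=\sigma_u\eta_v$
for neighbors $u,v$. Let $\wall(\eta)$ be the set of plaquettes whose white
corners have different values of $\eta$. For an arbitrary pair $(\sigma,\eta)$,
these increments sum to $\pm(\sigma_u-\sigma_{u'})(\eta_v-\eta_{v'})$ around a
plaquette, and to zero around any row of the cylinder on which $\sigma$ is
constant. Thus, on a box, on $G_n^+$ or on $G_n$,
\begin{equation}\label{eq:encode}
(\sigma,\eta)\text{ encodes a height function}\iff\wall(\eta)\subset E(\sigma)\,,
\end{equation}
and in that case its weight is $\bc^{|E(\sigma)\setminus\wall(\eta)|}$.

A \emph{white cluster} of $\omega$ is a component of the graph on the white
sites formed by the white diagonals of the plaquettes not in $\xi$.

\begin{lemma}\label{lem:coupling}
Let $G$ be either $G_n$ or a box whose black boundary sites are merged into one
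vertex. Sample $\omega\sim\mu_G$, and let $\eta$ be given by independent uniform
signs on the white clusters. Then $(\sigma,\eta)$ encodes a sample of the
six-vertex model, constrained to be constant on each set of merged sites.
\end{lemma}

\begin{proof}
The graph $G$ is planar and its faces are the white sites, so by Euler's formula
there are $|\xi|+k(\xi)-|V|+1$ white clusters. The joint law of
$(\sigma,\xi,\eta)$ is thus proportional to
$(\bc-1)^{|E(\sigma)\setminus\xi|}\one\{\wall(\eta)\subset\xi\subset E(\sigma)\}$.
Summing over $\xi$ gives $\bc^{|E(\sigma)\setminus\wall(\eta)|}$.
\end{proof}

The next lemma is a form of the classical equivalence between the XXZ and
Ashkin--Teller chains~\cite{KNK81}. For $\sigma,\tau\in\{\pm1\}^B$, let
$\Phi(\sigma,\tau)$ be the sum~\eqref{eq:Z} for $G_n^+$ with these values fixed
on $B$. For $\pi\in\{0,1\}^B$ put
\[
\widehat\Phi(\sigma,\pi)=2^{-|V(G_n^+)|}\sum_{\tau\in\{\pm1\}^B}
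\Phi(\sigma,\tau)\prod_{x\in B}\tau_x^{\pi_x}\,.
\]

\begin{lemma}\label{lem:wave}
For $s\in\{\pm1\}^n$ with $\sum_xs_x\in4\Z$, and $x\in B$, let
$\sigma_x(s)=(-1)^{(s_1+\cdots+s_x)/2}$ and $\pi_x(s)=\one\{s_x=s_{x+1}\}$. Then
$\psi_{n,M}(s)=\widehat\Phi(\sigma(s),\pi(s))$. Moreover,
\begin{equation}\label{eq:norm}
\|\psi_{n,M}\|^2=\|\widehat\Phi\|^2=2^{-|V(G_n)|}Z(G_n)\,.
\end{equation}
\end{lemma}

\begin{proof}
Expand the product in~\eqref{eq:Z} and sum over $\tau$. This shows that
$\widehat\Phi(\sigma,\pi)$ is the sum of $\bc^{|E(\sigma)\setminus\wall|}$ over
the extensions of $\sigma$ to $G_n^+$ and the sets $\wall\subset E(\sigma)$
whose vertices of odd degree are exactly $\{x\in B:\pi_x=1\}$. The vector $s$
determines $\sigma$ and $\eta$ on row $0$, and $\pi(s)$ records where $\eta$
changes sign. By planar duality, $\eta\mapsto\wall(\eta)$ is a bijection from
the extensions of this $\eta$ to the edge sets with the prescribed odd vertices.
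The first assertion now follows from~\eqref{eq:encode}; both sides vanish if
$\sum_xs_x\ne0$.

The map $s\mapsto(\sigma(s),\pi(s))$ is two-to-one onto the pairs with
$\sigma_0=1$ and $\sum_x\pi_x$ even. The function $\widehat\Phi$ is even in
$\sigma$ and vanishes when $\sum_x\pi_x$ is odd. This gives the first equality
in~\eqref{eq:norm}, and the second is Parseval's identity.
\end{proof}

\subsection{Singular values and matrix product states}\label{sub:sv}
For a matrix $K$ with singular values $\varsigma_1\ge\varsigma_2\ge\cdots$, let
$\|K\|_p=(\sum_j\varsigma_j^{\,p})^{1/p}$, so that $\|K\|_2$ is the Euclidean
norm of its entries. Passing to a submatrix does not increase $\|K\|_p$. The
inequalities of Rotfel'd and Horn (see~\cite[Chapters III--IV]{Bh97}) give, for
$0<p\le1$,
\begin{equation}\label{eq:schatten}
\|K+K'\|_p^p\le\|K\|_p^p+\|K'\|_p^p\,,\qquad
\|K_1\cdots K_m\|_{2/m}\le\prod_{i=1}^m\|K_i\|_2\,.
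\end{equation}

A vector is an MPS of bond dimension $D$ if and only if it has rank at most $D$
at every cut. Let $\trunc_D(v)$ be obtained from $v$ by keeping only the $D$
largest terms of the singular value decomposition at the cuts $1,2,\ldots$ in
turn. Each step can be written as a projection acting on either side of its cut,
so it does not increase the rank at any other cut. The result thus has bond
dimension $D$. If $v$ is given as an MPS, then $\trunc_D(v)$ is computed in time
polynomial in its size~\cite[\S4.5]{Sch11}.

\begin{fact}[{\cite[Lemma 1]{VC06}}]\label{fact:VC}
If a unit vector on $n$ sites has $\sum_{j>r}\varsigma_j^2\le t$ at every cut,
then it is within distance $\sqrt{2nt}$ of an MPS of bond dimension $r$.
\end{fact}

\section{Equilibrium estimates}\label{sec:equilibrium}

In this section, a \emph{dual path} is a path along the white diagonals of
plaquettes that are not in $\xi^+$, and \emph{dual clusters} are defined
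accordingly. Thus dual paths may cross edges of $\xi^-$, whereas white clusters
may not.

\subsection{Crossing probabilities}
Let $\cO(z,r)$ be the increasing event that no dual path joins $\Lambda_r(z)$ to
$\partial\Lambda_{2r}(z)$.

\begin{lemma}\label{lem:rsw}
For every $r\ge r_0$ and every boundary condition $\zeta$ on
$\partial\Lambda_{2r}(z)$,
\[
\mu^\zeta_{\Lambda_{2r}(z)}(\cO(z,r))\ge p_0\,.
\]
\end{lemma}

\begin{proof}
By monotonicity we may take $\zeta$ to be minimal: all spins minus, and wired
together. Lemma~\ref{lem:coupling} then gives a height function equal to $2$ on
the black boundary sites, and so to $1$ or $3$ on the white ones. Along a dual
path the height can change only across an edge of $\xi^-$, whose endpoints have
height $2$ modulo $4$. A dual path from the boundary therefore sees only the
heights $1$ and $3$. If it reaches $\Lambda_r(z)$, then a nearest-neighbor path
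with $h\le5$ joins the boundary to $\Lambda_{r-1}(z)$. Now condition on the
boundary heights and apply Theorem~\ref{thm:DKMO}.
\end{proof}

\begin{definition}[strips and layers]\label{def:layers}
Fix $m\ge1$, set $L=1000m$, and let $\ell\ge10L$ be even. For $y\ge0$ define
\[
\theta(x,y)=\frac{y+L}{\min\{x,\ell-x\}}\quad\text{if }0<x<\ell\,,\qquad
\theta(x,y)=\infty\quad\text{otherwise}\,.
\]
Let $t_j=\frac12+\frac j{6m}$. For $1\le j\le3m$, the \emph{strip} $S_j$
consists of the plaquettes above row $0$ whose centers satisfy
$t_{j-1}\le\theta<t_j$. For $1\le i\le m$, the \emph{layer} $W_i$ is
$S_{3i-2}\cup S_{3i-1}\cup S_{3i}$.
\end{definition}

Constants may depend on $m$ from now on. On a plaquette that meets
$\{\theta\le1\}$, the function $\theta$ varies by at most $3/L$. Each strip $S$
is thus a tent-shaped topological rectangle. It is bounded by a lower staircase
$\partial_-S$, an upper staircase $\partial_+S$, and two segments of row $0$,
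its \emph{feet}, which lie within distance $3L$ of $0$ and $\ell$. Only
consecutive strips share sites. We use the same notation for layers.

We will use the following tiling, with an integer parameter $J\ge10$. Cut each
band $2^i\le y\le2^{i+1}$ into squares $\Lambda_s(z)$, where $s=2^{i-J}$ and the
coordinates of $z$ are odd multiples of $s$. Do this only for $y\ge y_0$, where
$y_0=y_0(J)$ is a power of two so large that $s\ge8r_0+8$ in all these bands.
The squares that meet $\{\frac12\le\theta\le1\}$ are the \emph{tiles}, and
$\Lambda_{2s}(z)$ is the \emph{double} of $\Lambda_s(z)$. The following are
immediate from the definitions.
\begin{enumerate}[(T1)]
\item Each band contains at most $C(J)$ tiles, so there are at most
$C(J)\log\ell$ in all. The strips have at most $C(J)$ sites with $y\le y_0$.
\item Each double meets at most an absolute number of others. The tiles can thus
be split into $\nu$ classes, with $\nu$ an absolute constant, such that the
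doubles within a class are disjoint.
\item If $\theta(x,y)\le1$, then $\theta$ varies by at most $10\cdot2^{-J}$ on
any square of side at most $4\cdot2^{-J}y$ that contains $(x,y)$. In particular,
this applies to the double of a tile.
\end{enumerate}

Let $\cC(S)$ be the event that no dual path in $S$ joins $\partial_-S$ to
$\partial_+S$. By planar duality, on this event a path of $\xi^+$ joins the two
feet. The next bound is the counterpart of the pinned crossing estimate
of~\cite[Proposition 3.1]{GL20}.

\begin{proposition}\label{prop:pinned}
There exists $C_0$ such that $\mu_S^\zeta(\cC(S))\ge\ell^{-C_0}$ for every strip
$S$ and every boundary condition $\zeta$ on $\partial_-S\cup\partial_+S$.
\end{proposition}

\begin{proof}
Let $S=S_j$ and $u=\frac12(t_{j-1}+t_j)$, and choose $J$ with
$10\cdot2^{-J}<1/(24m)$. Consider the tiles that meet the curve $\{\theta=u\}$,
and the plaquettes that meet its part $\{\theta=u,\,y\le y_0\}$. These
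plaquettes, and the doubles of these tiles, lie in $S$ and avoid its staircases.
Require $\cO(z,s)$ for each of the tiles, and require each of the plaquettes to
be in $\xi^+$. By~(T1), Lemmas~\ref{lem:mono} and~\ref{lem:rsw}, and the FKG
inequality, this has probability at least $\ell^{-C_0}$. It implies $\cC(S)$,
since a dual path between the staircases has to meet the curve.
\end{proof}

\subsection{Exponential moments of the number of bridges}

\begin{definition}
A \emph{bridge} of a strip $S$ is a cluster of $\xi\cap S$ that meets both
$\partial_-S$ and $\partial_+S$. The number of bridges is denoted by
$\Gamma(S)$.
\end{definition}

\begin{proposition}\label{prop:bridges}
For every $A>1$ there exists $C$ such that, for every strip $S$ and every
boundary condition $\zeta$ on $\partial_-S\cup\partial_+S$,
\[
\mu_S^\zeta\big[A^{\Gamma(S)}\big]\le\ell^C\,.
\]
\end{proposition}

We deduce this from an estimate at a single scale, whose proof follows that of
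the proposition. Let $\cA(z,r)=\Lambda_{2r}(z)\setminus\Lambda_r(z)$, and let
$N(z,r)$ be the number of clusters of $\xi\cap\cA(z,r)$ that meet both boundary
components of this annulus.

\begin{lemma}\label{lem:annulus}
There exist $\kappa,C_2>0$, depending only on $\Delta$, such that for every
$r\ge8r_0+8$ and every boundary condition $\zeta$ on $\partial\cA(z,r)$,
\[
\mu^\zeta_{\cA(z,r)}\big[e^{\kappa N(z,r)}\big]\le C_2\,.
\]
\end{lemma}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:bridges}}}]
As in Aizenman's bound on the number of spanning clusters~\cite{Ai97}, we gain
by counting each bridge in many disjoint corridors. Let $S=S_j$ and
$q=\lceil\nu\kappa^{-1}\log A\rceil$. Put $d=1/(6m(q+1))$ and $u_i=t_{j-1}+id$
for $1\le i\le q$, and choose $J$ with $10\cdot2^{-J}<d/2$. Let $\cT_i$ be the
set of tiles that meet $\{\theta=u_i\}$. By~(T3) their doubles lie in
$\{|\theta-u_i|<d/2\}$. In particular, these doubles lie in $S$, and the sets
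$\cT_i$ are disjoint. Let $\cT$ be their union.

By~(T1), at most $C(J)$ bridges have a site with $y\le y_0$. By~(T3), every
other bridge contains a path from $\{\theta<t_{j-1}+d/2\}$ to
$\{\theta>t_j-d/2\}$. For each $i$, this path visits some
$\Lambda_s(z)\in\cT_i$ and leaves its double, so it crosses $\cA(z,s)$. Distinct
bridges give distinct clusters of $\xi\cap\cA(z,s)$. Therefore
\[
q\,\big(\Gamma(S)-C(J)\big)\le\sum_{\Lambda_s(z)\in\cT}N(z,s)\,,
\qquad\text{and so}\qquad
A^{\Gamma(S)}\le A^{C(J)}\prod_{\Lambda_s(z)\in\cT}e^{\kappa N(z,s)/\nu}\,.
\]
Apply H\"older's inequality to the $\nu$ classes of~(T2). Within a class the
annuli are disjoint, so we may use the domain Markov property and
Lemma~\ref{lem:annulus} for one annulus at a time. This bounds the expectation
of the product by $C_2^{|\cT|/\nu}$, which is at most $\ell^C$ by~(T1).
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:annulus}}}]
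Write $\cA=\cA(z,r)$ and $N(z,r)=N^++N^-$, according to the spins of the
clusters. By symmetry and the Cauchy--Schwarz inequality, it suffices to prove a
uniform exponential tail for $N^+$. Consecutive crossing clusters of $\xi^+$ are
separated by a dual crossing of $\cA$. Hence $N^+\le N^*+1$, where $N^*$ is the
number of dual clusters of $\cA$ that cross it.

Go through the white sites of the inner boundary in a fixed order. For each,
expose its dual cluster in $\cA$ by revealing $\omega$ on the plaquettes of
$\cA$ with a corner in that cluster. Stop when the $j$-th crossing cluster has
been exposed. Let $\cD$ be the set of white sites in the exposed clusters, and
let $F$ be the set of unrevealed plaquettes of $\cA$. Then
\begin{equation}\label{eq:screen}
\text{every plaquette of $\cA$ with exactly one white corner in $\cD$ is in }
\xi^+\,,
\end{equation}
and any further crossing cluster uses only plaquettes of $F$.

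Let $s=\lfloor r/8\rfloor$. Cover the square halfway between the two boundary
components by at most $Q$ boxes $\Lambda_s(z')$, with $Q$ an absolute constant,
such that each $\Lambda_{2s}(z')$ lies in the interior of $\cA$. Let $\cE_{z'}$
be the increasing event that no dual path in $F$ joins $\Lambda_s(z')$ to
$\partial\Lambda_{2s}(z')$.

\begin{claim}
Given the revealed plaquettes, each $\cE_{z'}$ has probability at least $p_0$.
\end{claim}

\begin{proof}
Let $\Lambda=\Lambda_{2s}(z')$, $F'=F\cap\Lambda$ and $U=\Lambda\setminus F'$.
Condition further on all of $\omega$ outside $F'$, and let $\zeta_0$ be the
boundary condition induced on $F'$. A vertex off $\partial\Lambda$ that is
shared by $F'$ and $U$ has white neighbors both in $\cD$ and outside it, so its
spin is plus by~\eqref{eq:screen}.

Define two configurations $\omega_1,\omega_2$ on $U$. In both, the spins on
$\partial\Lambda$ are minus and the edges meeting $\partial\Lambda$ are closed.
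Elsewhere $\omega_1$ agrees with $\omega$, while $\omega_2$ has all spins plus
and all edges open. Together with the minimal boundary condition on
$\partial\Lambda$, they induce boundary conditions $\zeta_1,\zeta_2$ on $F'$. By
the previous paragraph $\zeta_0\ge\zeta_1$, and $\zeta_1,\zeta_2$ differ only in
the wiring of plus vertices.

We check that $\mu_{F'}^{\zeta_1}=\mu_{F'}^{\zeta_2}$. Complete a configuration
on $F'$ by $\omega_i$, for $i=1,2$. By Euler's formula for $\xi^+$, it is enough
to show that the resulting numbers of dual clusters in $\Lambda$ differ by an
amount that does not depend on the configuration on $F'$. No plaquette meeting
$\partial\Lambda$ is in $\xi^+$, so the white corners of these plaquettes lie in
a single dual cluster. By~\eqref{eq:screen}, every other dual cluster is either
contained in $\cD$ or disjoint from it. Those of the first kind do not depend on
the configuration on $F'$, and those of the second kind do not depend on $i$.
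This proves the equality.

Finally, $\omega_2$ is the largest configuration on $U$ with minus spins on
$\partial\Lambda$. So $\mu_{F'}^{\zeta_2}$, and with it $\mu_{F'}^{\zeta_0}$,
dominates the marginal on $F'$ of the measure on $\Lambda$ with minimal boundary
condition. Since $\cE_{z'}\supset\cO(z',s)$, Lemma~\ref{lem:rsw} gives the
claim.
\end{proof}

By the FKG inequality, all the events $\cE_{z'}$ occur with conditional
probability at least $p_0^Q$, and in that case $N^*=j$. Thus $N^*\ge j+1$ has
probability at most $(1-p_0^Q)^j$, as required.
\end{proof}

\subsection{Decoupling across a crossing}
Let $S$ be a strip, or a band of consecutive rows of plaquettes around the
cylinder. For a band, $\partial_\pm S$ are its top and bottom rows of sites and
$\cC(S)$ is defined as before. Consider a graph whose edges are partitioned as
$E_-\cup S\cup E_+$, where $E_-$ and $E_+$ share no vertices and $E_\pm$ meets
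$S$ only along $\partial_\pm S$. For a configuration $\alpha$ on $E_-$, let
$\mu^\alpha$ be the measure on $S\cup E_+$ with the boundary condition induced
by $\alpha$. The next lemma is the usual coupling beyond a crossing, as
in~\cite{LS12,GL20}.

\begin{lemma}\label{lem:decouple}
If $\alpha\le\alpha'$, then for every configuration $\beta$ on $E_+$,
\[
\mu^\alpha\big(\cC(S),\ \omega_{E_+}=\beta\big)\le
\mu^{\alpha'}\big(\omega_{E_+}=\beta\big)\,.
\]
\end{lemma}

\begin{proof}
Sample $\omega\sim\mu^\alpha$ and $\omega'\sim\mu^{\alpha'}$ one plaquette at a
time, keeping $\omega\le\omega'$ by Lemma~\ref{lem:mono}. Begin by exposing the
dual clusters of $\omega$ in $S$ that meet $\partial_-S$. On $\cC(S)$, this
determines the lowest path $\gamma$ of $\xi^+$ that joins the feet, or winds
around the cylinder, and reveals no edge above it. Next sample the remaining
edges below $\gamma$. In both configurations $\gamma$ is open with plus spins.
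The edges above it, including $E_+$, meet the other edges only at vertices of
$\gamma$. They therefore have the same boundary condition in $\omega$ and
$\omega'$, and we sample them identically. So $\omega_{E_+}=\omega'_{E_+}$
whenever $\omega\in\cC(S)$.
\end{proof}

\begin{corollary}\label{cor:ratio}
Let $W$ be a layer, regarded as a graph by itself. If $\alpha$ and $\beta$ are
configurations on its lower and upper strips, then their marginal probabilities
satisfy
\[
\ell^{-2C_0}\mu_W(\alpha)\mu_W(\beta)\le\mu_W(\alpha,\beta)\le
\ell^{2C_0}\mu_W(\alpha)\mu_W(\beta)\,.
\]
\end{corollary}

\begin{proof}
Let $S$ be the middle strip and let $\alpha\le\alpha'$. By
Proposition~\ref{prop:pinned}, the event $\cC(S)$ has probability at least
$\ell^{-C_0}$ given $\alpha$ and $\beta$. So Lemma~\ref{lem:decouple} yields
$\ell^{-C_0}\mu^\alpha(\beta)\le\mu^{\alpha'}(\beta)$. Flipping all spins
reverses the order, and gives the same inequality with $\alpha$ and $\alpha'$
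exchanged. Taking $\alpha'$ maximal, we see that the values of
$\mu^\alpha(\beta)$ for different $\alpha$ are within a factor $\ell^{2C_0}$ of
each other.
\end{proof}

\section{Matrix tools}

In this section we turn the estimates of~\S\ref{sec:equilibrium} into a
statement about transfer matrices, and analyze the iteration that the algorithm
performs.

\subsection{Rank-one modifications of layers}
Let $W$ be a layer, and let $a$ and $b$ be assignments of $(\sigma,\tau)$ to the
black sites of $\partial_-W$ and $\partial_+W$. Define $K_W(a,b)$ to be the
sum~\eqref{eq:Z} for the graph $W$ with these values fixed. All other spins,
including the remaining ones on the feet, are summed over. We say that a copy of
$W$ is \emph{inserted} in a graph $G$ if it is a subgraph that meets the other
edges of $G$ only along $\partial_-W\cup\partial_+W$. In that case $W$ enters
$Z(G)$ only through the matrix $K_W$.

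The following plays the role of the bridge modification of~\cite[\S4.1]{GL20}.

\begin{proposition}\label{prop:rank-one}
For each layer $W$ there is a matrix $R_W(a,b)=f(a)g(b)$, with $f,g\ge0$, such
that $K_W\le R_W$ entrywise and the following holds. Let $G$ be any finite graph
in which at most $2m$ edge-disjoint copies of layers are inserted. Let $Z'(G)$
be obtained from $Z(G)$ by replacing $K_W$ with $R_W$ for each of them. Then
\[
Z(G)\le Z'(G)\le\ell^CZ(G)\,,
\]
where $C$ does not depend on $G$.
\end{proposition}

\begin{proof}
For a configuration $\omega$ on $W$, let $\alpha$ and $\beta$ be its
restrictions to the lower and upper strips, and let $\Gamma_\alpha,\Gamma_\beta$
be their numbers of bridges. Write $(a,b)\sim\omega$ if the $\sigma$-values of
$a,b$ agree with $\omega$ and their $\tau$-values are equal at any two sites
connected in $\xi$. Define $a\sim\alpha$ and $b\sim\beta$ in the same way, using
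only connections within the respective strip. Let $k_\partial$ be the number of
clusters of $\xi$ that meet $\partial_-W\cup\partial_+W$. Then
\begin{equation}\label{eq:K}
K_W(a,b)=Z(W)\,\mu_W\big[2^{-k_\partial}\one\{(a,b)\sim\omega\}\big]\,.
\end{equation}
Let $k_\alpha$ count the clusters of $\alpha$ that meet $\partial_-W$, and
$k_\beta$ the clusters of $\beta$ that meet $\partial_+W$. Any of these that is
not a bridge is an entire cluster of $\xi$, so
\begin{equation}\label{eq:k}
k_\alpha+k_\beta-\Gamma_\alpha-\Gamma_\beta\le k_\partial\le k_\alpha+k_\beta\,.
\end{equation}
Define
\[
R_W(a,b)=\ell^{2C_0}Z(W)\,
\mu_W\big[2^{\Gamma_\alpha-k_\alpha}\one\{a\sim\alpha\}\big]\,
\mu_W\big[2^{\Gamma_\beta-k_\beta}\one\{b\sim\beta\}\big]\,.
\]
The first inequality in~\eqref{eq:k} and the upper bound of
Corollary~\ref{cor:ratio} give $K_W\le R_W$, and hence $Z(G)\le Z'(G)$. The
lower bound of that corollary and the second inequality in~\eqref{eq:k} give
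\begin{equation}\label{eq:R}
R_W(a,b)\le\ell^{4C_0}Z(W)\,\mu_W\big[2^{\Gamma_\alpha+\Gamma_\beta}\,
2^{-k_\partial}\one\{a\sim\alpha\}\one\{b\sim\beta\}\big]\,.
\end{equation}

Now expand the edges of $G$ outside the layers into open and closed ones as
well, and fix a configuration $\omega$ on all of $G$. Let $\Gamma$ be the total
number of bridges in the lower and upper strips of the inserted layers.
With~\eqref{eq:K} in every layer, the sum over the remaining $\tau$-spins gives
the weight $Z(G)\mu_G(\omega)$. Using~\eqref{eq:R} instead has two effects.
First, it multiplies this weight by at most $\ell^{8mC_0}2^\Gamma$. Second, it
relaxes the constraints on $\tau$. The original constraints are restored by at
most $\Gamma$ equations $\tau_u=\tau_v$, since the only connections that were
dropped are between bridges. Each equation reduces the number of solutions by a
factor of at most $2$. Therefore
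\[
Z'(G)\le\ell^{8mC_0}\,Z(G)\,\mu_G\big[4^\Gamma\big]\,.
\]
The strips are edge-disjoint, so we may apply the domain Markov property and
Proposition~\ref{prop:bridges} to one at a time. This gives
$\mu_G[4^\Gamma]\le\ell^C$.
\end{proof}

Entrywise bounds of rank one control singular values in the following way.

\begin{lemma}\label{lem:product}
Suppose that $0\le K_i\le R_i=f_ig_i^{\mathsf T}$ entrywise for $1\le i\le m$,
where $f_i,g_i\ge0$. Then $\|K_1\cdots K_m\|_{2/m}\le\|R_1\cdots R_m\|_2$.
\end{lemma}

\begin{proof}
By continuity we may assume that $f_i,g_i>0$. For $1\le i<m$ let $D_i$ be the
diagonal matrix with entries $\sqrt{f_{i+1}/g_i}$, and let $D_0,D_m$ be identity
matrices. Then
$\|D_ig_i\|^2=\|D_i^{-1}f_{i+1}\|^2=\langle g_i,f_{i+1}\rangle$.
By~\eqref{eq:schatten},
\[
\|K_1\cdots K_m\|_{2/m}\le\prod_{i=1}^m\|D_{i-1}^{-1}K_iD_i\|_2
\le\|f_1\|\,\|g_m\|\prod_{i=1}^{m-1}\langle g_i,f_{i+1}\rangle
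=\|R_1\cdots R_m\|_2\,.\qedhere
\]
\end{proof}

\subsection{Truncated power iteration}
Here all vectors lie in $(\R^2)^{\otimes n}$. Let $\chi$ be a unit MPS of bond
dimension $r$, and let $e(v)$ be the distance from $v$ to the line $\R\chi$.

\begin{lemma}\label{lem:trunc}
Let $D>r$ and $\varkappa=\sqrt{r/(D-r)}$. For every $v$, the vector
$v'=\trunc_D(v)$ satisfies
\[
e(v')\le(1+\varkappa)^ne(v)\,,\qquad
|\langle\chi,v'-v\rangle|\le n\varkappa(1+\varkappa)^ne(v)\,.
\]
\end{lemma}

\begin{proof}
It suffices to show that truncating at a single cut multiplies $e(v)$ by at most
$1+\varkappa$ and changes $\langle\chi,v\rangle$ by at most $\varkappa e(v)$.
View vectors as matrices at that cut. The truncation of $v$ is $Pv$, where $P$
is an orthogonal projection and $(I-P)v$ has operator norm
$\varsigma_{D+1}(v)$. Let $Q$ be an orthogonal projection of rank at most $r$
with $\chi Q=\chi$, and write $v=a\chi+u$ with $\|u\|_2=e(v)$. By Weyl's
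inequality $\varsigma_{D+1}(v)\le\varsigma_{D-r+1}(u)\le e(v)/\sqrt{D-r}$, so
\[
\|(I-P)vQ\|_2\le\sqrt r\,\varsigma_{D+1}(v)\le\varkappa e(v)\,.
\]
This bounds $|\langle\chi,v-Pv\rangle|=|\langle\chi,(I-P)vQ\rangle|$. Moreover,
\[
Pv-a\chi=\big(Pu+(I-P)uQ\big)-(I-P)vQ\,,
\]
and the two terms in parentheses are orthogonal, so their sum has norm at most
$\|u\|_2$.
\end{proof}

\begin{proposition}\label{prop:power}
Let $T$ be a symmetric operator with a unit eigenvector $\psi$ of eigenvalue
$\lambda>0$, whose other eigenvalues have modulus at most $(1-\gamma)\lambda$,
where $0<\gamma<1$. Let $t_\star\ge1$ and $\epsilon\in(0,1)$, and suppose that
\[
\|\chi-\psi\|\le\rho:=\frac{\gamma\epsilon}{100\,t_\star}\,,\qquad
D\ge r+r\Big(\frac{100\,n\,t_\star}\gamma\Big)^2\,.
\]
Let $v_0$ be a unit vector with $\langle\chi,v_0\rangle\ge1/t_\star$, and let
$v_{j+1}$ be the normalization of $\trunc_D(Tv_j)$. Then
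$\|v_j-\psi\|\le\epsilon$ for all $j\ge2\gamma^{-1}\log(10t_\star/\epsilon)$.
\end{proposition}

\begin{proof}
We may assume that $\lambda=1$. Conjugating $T$ by the rotation that takes
$\psi$ to $\chi$ gives an operator with the same spectrum and with leading
eigenvector $\chi$, at distance at most $2\rho$ from $T$.

Let $t(v)=e(v)/\langle\chi,v\rangle$. Suppose that $a=\langle\chi,v\rangle>0$
and $t=t(v)\le t_\star$, as is the case for $v_0$. Then $\|v\|\le2at_\star$, so
$2\rho\|v\|\le a\gamma\epsilon/25$, and
\[
\langle\chi,Tv\rangle\ge a\big(1-\tfrac\gamma{25}\big)\,,\qquad
e(Tv)\le a\big((1-\gamma)t+\tfrac{\gamma\epsilon}{25}\big)\le at_\star\,.
\]
In Lemma~\ref{lem:trunc} we have $n\varkappa\le\gamma/(100t_\star)$, and so
$(1+\varkappa)^n\le1+\gamma/50$. Thus $v'=\trunc_D(Tv)$ satisfies
$\langle\chi,v'\rangle\ge a(1-3\gamma/50)>0$ and
\[
t(v')\le\frac{1+\gamma/50}{1-3\gamma/50}
\Big((1-\gamma)t+\frac{\gamma\epsilon}{25}\Big)
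\le\Big(1-\frac\gamma2\Big)t+\frac{\gamma\epsilon}{20}\le t_\star\,.
\]
By induction $t(v_j)\le e^{-\gamma j/2}t_\star+\epsilon/10$, which is at most
$\epsilon/5$ for $j$ as in the statement. To conclude, note that
$\|v_j-\psi\|\le t(v_j)+\rho$.
\end{proof}

\section{Proof of main result}

We prove the three parts of Theorem~\ref{thm:three}
in~\S\S\ref{sub:schmidt}--\ref{sub:gap}, and then deduce Theorem~\ref{mainthm}
in~\S\ref{sub:algorithm}.

\subsection{Schmidt coefficients}\label{sub:schmidt}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:three}(a)}}]
Decreasing $p$ if necessary, assume that $p=2/m$ for an integer $m\ge2$. Moving
the cut past one spin changes $\|\cdot\|_p^p$ by a factor of at most $2$: split
the vector according to that spin and use~\eqref{eq:schatten}. So we may assume
that the cut is at an even $\ell\le n-2$. We may also assume that $\ell\ge10L$,
since the rank is at most $2^\ell$. By~\eqref{eq:limit}, it suffices to bound
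$\|\psi_{n,M}\|_p/\|\psi_{n,M}\|_2$ uniformly in $M$.

We first pass to $\Phi$. View $\Phi$ and $\widehat\Phi$ as matrices whose rows
are indexed by the variables on $B\cap[0,\ell]$ and whose columns are indexed by
the others. Split $\psi_{n,M}$ into $32$ pieces, according to
$s_1,s_\ell,s_{\ell+1},s_n$ and $s_1+\cdots+s_\ell$ modulo $4$. In each piece,
discard the columns for which $\sum_xs_x\notin4\Z$, as they vanish. Within a
piece, $(\sigma(s),\pi(s))$ is fixed at $0$ and $\ell$. On $B\cap(0,\ell)$ it is
an injective function of $s_1,\ldots,s_\ell$, and on $B\cap(\ell,n)$ it is an
injective function of $s_{\ell+1},\ldots,s_n$. By Lemma~\ref{lem:wave}, each
piece is thus a submatrix of $\widehat\Phi$. Up to a scalar, $\widehat\Phi$ is
obtained from $\Phi$ by an orthogonal transformation at each site. Together
with~\eqref{eq:norm}, this gives
\begin{equation}\label{eq:to-Phi}
\frac{\|\psi_{n,M}\|_p^p}{\|\psi_{n,M}\|_2^p}\le
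32\,\frac{\|\Phi\|_p^p}{\|\Phi\|_2^p}\,,\qquad\text{where}\quad
\|\Phi\|_2^2=Z(G_n)\,.
\end{equation}

Place the layers $W_1,\ldots,W_m$ of Definition~\ref{def:layers} in $G_n^+$. Let
$W_0$ be the set of plaquettes below $W_1$, and let $W_{m+1}$ be the rest of
$G_n^+$. Put
\begin{equation}\label{eq:B0}
B_0=\{x\in B:3L<x<\ell-3L\}\,,\qquad B_1=(B\cap[0,\ell])\setminus B_0\,,\qquad
B_2=B\setminus[0,\ell]\,.
\end{equation}
The sites of $B_0$ belong only to $W_0$, those of $B_2$ belong only to
$W_{m+1}$, and $|B_1|\le C$. Let $K_0$ be the partition function of $W_0$, as a
matrix indexed by the spins on $B_0$ and on $\partial_-W_1$. Let $K_{m+1}$ be
that of $W_{m+1}$, indexed by the spins on $\partial_+W_m$ and on $B_2$. For
$1\le i\le m$ let $K_i=K_{W_i}$.

For an assignment $\varphi$ of spins to $B_1$, let $\Phi_\varphi$ be the
corresponding block of rows of $\Phi$. Then
$\Phi_\varphi=K_0^\varphi K_1^\varphi\cdots K_{m+1}^\varphi$, where
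$K_i^\varphi\le K_i$ keeps only the terms that agree with $\varphi$. Absorb
$K_0^\varphi$ and $K_{m+1}^\varphi$ into the adjacent factors. The two new
factors are bounded by $K_0R_{W_1}$ and $R_{W_m}K_{m+1}$, which again have rank
one. By Lemma~\ref{lem:product},
\[
\|\Phi_\varphi\|_p^2\le\|K_0R_{W_1}\cdots R_{W_m}K_{m+1}\|_2^2=Z'(\widetilde G)\,,
\]
where $\widetilde G$ consists of $G_n^+$ and its mirror image, glued only along
$B_0\cup B_2$. The $2m$ layers are inserted in $\widetilde G$, because their
feet are not glued. By Proposition~\ref{prop:rank-one} and
Fact~\ref{fact:surgery},
$Z'(\widetilde G)\le\ell^CZ(\widetilde G)\le C\ell^CZ(G_n)$. Summing over the
$4^{|B_1|}$ choices of $\varphi$ by~\eqref{eq:schatten}, we find that the bound
in~\eqref{eq:to-Phi} is at most $\ell^C$.
\end{proof}

\subsection{Overlap of consecutive ground states}\label{sub:overlap}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:three}(b)}}]
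Take $m=1$ and $\ell=n-2$. The overlap is positive for every $n$, so we may
assume that $\ell\ge10L$.

We first express it by partition functions. Let $s\in\{\pm1\}^\ell$ have sum in
$4\Z$, and let $\tilde s=(s,t,-t)$ with $t=\pm1$. The variables $(\sigma,\pi)$
of $s$ and $\tilde s$ agree at the black sites of $(0,\ell)$, and
$\sigma_0(\tilde s)=\sigma_\ell(\tilde s)=1$. As $t$ varies,
$(\pi_0(\tilde s),\pi_\ell(\tilde s))$ runs over the two pairs whose sum is
$\pi_0(s)$ modulo $2$. Hence
\[
\sum_{t=\pm1}\tau_0^{\pi_0(\tilde s)}\tau_\ell^{\pi_\ell(\tilde s)}
=2\cdot\one\{\tau_0=\tau_\ell\}\,\tau_0^{\pi_0(s)}\,.
\]
So $\sum_t\psi_{n,M}(s,t,-t)$ is given by the formula of Lemma~\ref{lem:wave},
applied to the graph obtained from $G_n^+$ by identifying the sites $0$ and
$\ell$ of row $0$. Let $G^\sharp$ be the result of gluing this graph to the
mirror image of $G_\ell^+$ along row $0$. The proof of~\eqref{eq:norm} then
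gives
$\langle\psi_{n,M},\psi_{\ell,M}\otimes\dimer\rangle
=2^{-|V(G^\sharp)|}Z(G^\sharp)$. Since
$2|V(G^\sharp)|=|V(G_n)|+|V(G_\ell)|-1$,
\begin{equation}\label{eq:overlap}
\frac{\langle\psi_{n,M},\psi_{\ell,M}\otimes\dimer/\sqrt2\rangle^2}
{\|\psi_{n,M}\|^2\,\|\psi_{\ell,M}\|^2}=\frac{Z(G^\sharp)^2}{Z(G_n)Z(G_\ell)}\,.
\end{equation}

For $i,j\in\{n,\ell\}$, let $G_{ij}$ consist of $G_i^+$ and the mirror image of
$G_j^+$, glued only along the set $B_0$ of~\eqref{eq:B0}. By
Fact~\ref{fact:surgery}, up to constant factors, $Z(G_{nn})$ equals $Z(G_n)$,
$Z(G_{\ell\ell})$ equals $Z(G_\ell)$, and both $Z(G_{n\ell})$ and
$Z(G_{\ell n})$ equal $Z(G^\sharp)$.

The layer $W=W_1$ is inserted in the upper half of $G_{ij}$, and separates the
rest of this graph into two parts. The part above $W$ depends only on $i$. The
other part, made of $W_0$ and the lower half, depends only on $j$. Thus
$Z(G_{ij})=\langle u_j,K_Wv_i\rangle$ for some nonnegative vectors $u_j,v_i$,
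and $Z'(G_{ij})=\langle u_j,f\rangle\langle g,v_i\rangle$. By
Proposition~\ref{prop:rank-one},
\[
Z(G_{nn})Z(G_{\ell\ell})\le Z'(G_{nn})Z'(G_{\ell\ell})
=Z'(G_{n\ell})Z'(G_{\ell n})\le\ell^{C}Z(G_{n\ell})Z(G_{\ell n})\,.
\]
So~\eqref{eq:overlap} is at least $n^{-C}$, and it remains to let $M\to\infty$.
\end{proof}

\subsection{The gap of the transfer matrix}\label{sub:gap}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:three}(c)}}]
By primitivity we may assume that $n$ is large. Consider a band $S$ of $n$ rows
of plaquettes. Its middle row of sites is covered by a bounded number of boxes
$\Lambda_r(z)$ with $r=\lfloor n/8\rfloor$, and the events $\cO(z,r)$ together
imply $\cC(S)$. By Lemma~\ref{lem:rsw} and the FKG inequality, $\cC(S)$ has
probability at least some $p_1(\Delta)\in(0,1)$ under every boundary condition.
For a band of $jn$ rows, $\cC(S)$ therefore fails with probability at most
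$\delta_j=(1-p_1)^j$, again under every boundary condition.

Let $\phi\perp\psi_n$ be a real unit eigenvector with eigenvalue $\lambda'\ne0$,
and let $F=\phi/\psi_n$, a function on $\Omega_n$. In the coupling of
Lemma~\ref{lem:coupling} on $G_n$, let $F_0$ and $F_1$ be the values of $F$ at
the increments of rows $0$ and $3jn$. As $M\to\infty$, the joint law of these
increments tends to $\psi_n(s)\,(T_n/\lambda)^{3jn}(s,s')\,\psi_n(s')$, so that
\begin{equation}\label{eq:cov}
\Cov(F_0,F_1)\to(\lambda'/\lambda)^{3jn}\,.
\end{equation}

Divide the plaquettes between these two rows into three bands $S',S,S''$ of $jn$
rows each, from bottom to top. Let $E_-$ and $E_+$ be the sets of all plaquettes
below and above $S$. Let $X_0$ be the average of $F_0$ when $\eta$ is sampled
using the white clusters of $\omega_{E_-}$ alone, and define $X_1$ from $F_1$
and $\omega_{E_+}$ likewise. On $\cC(S')\cap\cC(S'')$, open circuits confine the
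white clusters that meet row $0$ to $E_-$, and those that meet row $3jn$ to
$E_+$. On this event, the conditional expectations of $F_0$, $F_1$ and $F_0F_1$
given $\omega$ are $X_0$, $X_1$ and $X_0X_1$. Hence
\[
|\Cov(F_0,F_1)-\Cov(X_0,X_1)|\le C\|F\|_\infty^2\,\delta_j\,.
\]
By Lemma~\ref{lem:decouple} with $\alpha'$ maximal, the conditional law of
$\omega_{E_+}$ given $\omega_{E_-}$ is always within total variation distance
$\delta_j$ of one fixed law. So $|\Cov(X_0,X_1)|\le C\|F\|_\infty^2\delta_j$ as
well. By~\eqref{eq:cov},
$|\lambda'/\lambda|^{3jn}\le C\|F\|_\infty^2(1-p_1)^j$. Letting $j\to\infty$
gives $|\lambda'/\lambda|\le(1-p_1)^{1/(3n)}\le1-c_1/n$.
\end{proof}

\subsection{The algorithm}\label{sub:algorithm}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{mainthm}}}]
Let $p\in(0,1]$ be a small constant, to be chosen below, and set
\[
\gamma=\frac{c_1}n\,,\qquad t_\star=2n^{C_1}\,,\qquad
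\epsilon'=\min\Big\{\epsilon,\frac1{2t_\star}\Big\}\,,\qquad
\rho=\frac{\gamma\epsilon'}{100\,t_\star}\,.
\]
Let $4\le k\le n$ be even. By Theorem~\ref{thm:three}(a), at every cut of
$\psi_k$ we have $\sum_j\varsigma_j^{\,p}\le Q:=(2n)^C$, and so
\[
\sum_{j>r}\varsigma_j^2\le Q\,\varsigma_{r}^{\,2-p}\le Q\,(Q/r)^{(2-p)/p}
\le Q^{2/p}r^{-1/p}\,.
\]
By Fact~\ref{fact:VC}, there is an integer $r\le n^C\epsilon^{-2p}$ such that
each $\psi_k$ is within distance $\rho$ of a real unit MPS $\chi_k$ of bond
dimension $r$. The vectors $\chi_k$ are used only in the analysis. Let
$D=r+r\lceil100\,n\,t_\star/\gamma\rceil^2$.

The algorithm computes $\phi_4=\psi_4$ directly. Then, for $k=6,8,\ldots,n$, it
does the following.
\begin{enumerate}
\item Set $v=\phi_{k-2}\otimes\dimer/\sqrt2$.
\item Repeat $\lceil2\gamma^{-1}\log(10t_\star/\epsilon')\rceil$ times: replace
$v$ by the normalization of $\trunc_D(T_kv)$.
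\item Set $\phi_k=v$.
\end{enumerate}
Its output is $\phi_n$.

We show by induction that $\|\phi_k-\psi_k\|\le\epsilon'$. If this holds for
$k-2$, then by Theorem~\ref{thm:three}(b) the vector in step~(1) satisfies
\[
\langle\chi_k,v\rangle\ge n^{-C_1}-\epsilon'-\rho\ge1/t_\star\,.
\]
By Theorem~\ref{thm:three}(c), Proposition~\ref{prop:power} applies to $T_k$,
and it gives the claim for $k$.

It remains to bound the running time. In~\eqref{eq:T}, the factors to the right
of a site $x$ depend on those to its left only through $t_0$, $t_x$ and
$s_1+\cdots+s_x$. Thus $T_k$ maps an MPS of bond dimension $D$ to an explicit
MPS of bond dimension at most $4(n+1)D$. Each repetition in step~(2) therefore
takes time $(nD)^{C_3}$, where $C_3$ is an absolute constant
(see~\S\ref{sub:sv}). There are $O(n^2\log(n/\epsilon))$ repetitions in all, and
$D\le n^C\epsilon^{-2p}$. Choosing $p=\min\{1,\delta/(4C_3)\}$ gives a total
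time of at most $n^C\epsilon^{-\delta}$.
\end{proof}

\end{document}
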